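\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Lop}{\mathcal{L}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\Err}{\mathrm{Err}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Spontaneous stochasticity after blowup in the nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the focusing cubic Schr\"odinger equation in the plane is spontaneously stochastic for an infinite-dimensional family of smooth initial conditions, which blow up at $K\ge1$ points. The equation is regularized by a saturation of the nonlinearity of strength $\varepsilon$, and the initial condition is perturbed by a noise of amplitude $\sigma$. When $\varepsilon\to0$ with $\varepsilon^{3/4}\ll\sigma\ll\varepsilon^{1/2}$, the solutions converge in law. The limit is a solution of the ideal equation that is deterministic before the blowup and random afterwards: the collapsed cores expand again with independent, uniformly distributed phases. This law depends neither on the form of the saturation nor on the distribution of the nondegenerate noise. The threshold $\varepsilon^{3/4}$ is sharp.
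\end{abstract}

\section{Introduction}

The nonlinear Schr\"odinger (NLS) equation
\begin{equation}\label{nls}
i\psi_t+\Delta\psi+|\psi|^2\psi=0,\qquad x\in\R^2,
\end{equation}
is the basic model for the self-focusing of laser beams. Like the equations of an ideal fluid, it has no intrinsic length: it is invariant under $t,x,\psi\mapsto\lambda^2t,\lambda x,\lambda^{-1}\psi$. Its smooth solutions can reach zero scale in finite time. To continue them, one restores a small-scale physical effect and lets its strength vanish. If a weak noise is present and is removed at the same time, the limit may remain random, although both the limiting equation and its initial condition are deterministic. This is called \textit{spontaneous stochasticity}.

The idea goes back to Lorenz~\cite{Lorenz}. It is supported by simulations of shell models~\cite{M16,Bandak}, shear layers~\cite{TBM} and collapsing waves~\cite{Ruff}. Mailybaev and Raibekas~\cite{MR} explained the phenomenon and its universality by a renormalization group (RG) theory for lattice models with discrete time. One of their examples is observed numerically to be deterministic until a blowup and stochastic afterwards. They asked how to reach physical systems, which have continuous time and conservation laws. Rigorous results are also available for singular ordinary differential equations~\cite{DMR}, for three point vortices~\cite{GV}, and for a passive scalar in a prescribed rough flow with random diffusivity~\cite{RSV}.

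Here we establish the whole scenario for equation (\ref{nls}): smooth initial data, blowup, convergence to a random continuation, and universality of its law. We are not aware of an earlier published result of this kind for a Hamiltonian partial differential equation. We consider solutions in which $K$ cores collapse at the pseudo-conformal rate on a smooth background. The main step is to prove that saturation arrests the collapse at a scale $\ell\sim\varepsilon^{1/4}$, after which the cores expand with the phases
\begin{equation}\label{intro}
\theta_j^+=\theta_j^-+\frac1\ell\,F\Big(\frac{m_j(w)}{\ell^2}\Big),\qquad j=1,\dots,K.
\end{equation}
Here $\theta_j^-$ are the incoming phases, $w$ is a small perturbation of the initial condition, $m_j$ are independent linear functionals, and $F$ is an elliptic integral. Thus a perturbation is amplified by the factor $\ell^{-3}$, and a vanishing noise randomizes the phases completely.

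The loss of phase in a collapse has a long history. Merle~\cite{Merle92a} found that the minimal-mass blowup solution can be continued with any phase, depending on the approximating sequence; he studied saturated approximations in~\cite{Merle92b}. Merle, Rapha\"el and Szeftel~\cite{MRS} recovered this behavior of the phase for Bourgain--Wang solutions. Fibich and Klein~\cite{FK} compared several regularizations by asymptotic and numerical methods; see also~\cite{EM}. The effect was observed in laser experiments~\cite{Shim}, and the approach to a uniform phase over long propagation distances was studied in~\cite{SDF}. What is new here is the proof of (\ref{intro}) for all perturbations in a ball of radius proportional to $\ell^2$, and the limit law that follows from it. The reduced equation behind (\ref{intro}) comes from formal modulation theory~\cite{FP}. To justify it we adapt the mixed energy--Morawetz functional of Rapha\"el and Szeftel~\cite{RS}, and we use local masses as in~\cite{RSZ}.

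Sections~\ref{sec_model} and~\ref{sec_reg} describe the ideal and regularized problems. Section~\ref{sec_det} states the deterministic result. Spontaneous stochasticity is deduced from it in Section~\ref{sec_ss}, and Section~\ref{sec_proof} contains its proof. Section~\ref{sec_disc} discusses the limitations. The Appendix treats the linearized equation and the construction of ideal solutions.

\section{Model}\label{sec_model}

We write $\|\cdot\|$ for the $L^2$ norm, $\langle u,v\rangle=\re\int u\bar v$, $H^\infty=\bigcap_kH^k$ and $\T=\R/2\pi\mathbb Z$. The symbol $O(s^\infty)$ means $O(s^n)$ for every $n$ as $s\to0$. The ideal equation (\ref{nls}) conserves the mass $\|\psi\|^2$ and the energy $E_0(\psi)=\int|\nabla\psi|^2-\frac12|\psi|^4$.

Let $Q$ be the positive radial solution of $\Delta Q-Q+Q^3=0$ in $H^1$. It is smooth, decays exponentially with all its derivatives, and has $E_0(Q)=0$. Put $M=\int Q^2$ and $\kappa=\int|y|^2Q^2$. For $t\ne0$, equation (\ref{nls}) has the solution
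\begin{equation}\label{S}
S(t,x)=\frac1{|t|}\,Q\Big(\frac x{|t|}\Big)\exp\Big(\frac{i|x|^2}{4t}-\frac it\Big),
\end{equation}
which collapses as $t\nearrow0$ and expands for $t>0$.

Fix distinct points $x_1,\dots,x_K$ and any function $z_*\in H^\infty$ that vanishes to infinite order at these points. Let $z$ be the local solution of (\ref{nls}) with $z(0)=z_*$. By the equation, all space-time derivatives of $z$ vanish at $(0,x_j)$. For $\theta\in\T^K$ we set
\[
S_j=e^{i\theta_j}S(t,x-x_j),\qquad \Phi_\theta=z+S_1+\dots+S_K .
\]

\begin{proposition}\label{prop_ideal}
There is $T>0$ such that, for every $\theta$, equation (\ref{nls}) has exactly one solution $\Psi_\theta\in C([-T,T]\setminus\{0\};H^\infty)$ with $\Psi_\theta-\Phi_\theta=O(|t|^\infty)$ in every $H^k$. These bounds are uniform in $\theta$, and $\Psi_\theta$ depends continuously on $\theta$.
\end{proposition}

Solutions of this type are due to Merle~\cite{Merle90}, Bourgain and Wang~\cite{BW}, and R\"ockner, Su and Zhang~\cite{RSZ}. The Appendix gives a short proof of the version stated here. For $K=1$ and $z_*=0$ we have $\Psi_\theta=S_1$. Up to symmetries, this case covers all $H^1$ solutions that blow up in finite time with the minimal mass $M$~\cite{Merle93}.

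We now fix $\theta^-\in\T^K$ and consider the smooth initial condition
\begin{equation}\label{ic}
\psi(-T)=\psi_0:=\Psi_{\theta^-}(-T).
\end{equation}
Its solution blows up at $t=0$ and has the continuations
\begin{equation}\label{cont}
\widehat\Psi_\theta(t)=\begin{cases}\Psi_{\theta^-}(t),&t<0;\\ \Psi_\theta(t),&t>0;\end{cases}\qquad\theta\in\T^K.
\end{equation}
Each of them solves (\ref{nls}) for $t\ne0$ and tends weakly in $L^2$ to $z_*$ as $t\to0$. Each has mass $KM+\|z_*\|^2$ and energy $K\kappa/4+E_0(z_*)$ on both sides of the blowup. We regard them as elements of the space $\mathcal X=C([-T,T]\setminus\{0\};H^1)$ with locally uniform convergence. The map $\theta\mapsto\widehat\Psi_\theta$ is continuous. It is also injective, since $\int\Psi_\theta\,\overline{S(t,x-x_j)}\,dx\to Me^{i\theta_j}$ as $t\to0$.

\section{Regularized solutions}\label{sec_reg}

In a real medium the nonlinear response weakens at high intensity. We model this effect as follows.

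\begin{definition}
A \textit{saturation} is a smooth function $h:[0,\infty)\to\R$ with $h(0)=0$ and $h'(0)=1$, which grows at most polynomially together with each of its derivatives. A \textit{regularized solution} is a solution of
\begin{equation}\label{reg}
i\psi_t+\Delta\psi+f(\psi)=0,\qquad f(\psi)=\big(1-h(\varepsilon|\psi|^2)\big)|\psi|^2\psi,\qquad \varepsilon>0.
\end{equation}
\end{definition}

The standard examples are the cubic--quintic medium, $h(s)=s$, and the saturable medium, $h(s)=s/(1+s)$. Equation (\ref{reg}) conserves the mass and the energy
\[
E(\psi)=\int|\nabla\psi|^2-A(|\psi|^2),\qquad A(\rho)=\int_0^\rho s\big(1-h(\varepsilon s)\big)ds .
\]
We use the following facts from the local $H^1$ theory~\cite{Caz}. A solution with $H^3$ data exists, is unique and stays in $H^3$ as long as its $H^1$ norm is bounded. If this norm is at most $B\ge1$ on a subinterval of $[-T,T]$, then on this subinterval
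\begin{equation}\label{str}
\|\psi\|_{L^q_tW^{1,r}_x}\le CB^C\quad\text{for}\quad \tfrac1q+\tfrac1r=\tfrac12,\ q>2,
\end{equation}
with $C$ independent of $\varepsilon\in[0,1]$.

The regularization scale $\ell$ is defined by
\begin{equation}\label{ell}
\frac{\kappa\ell^4}{4}=\frac\varepsilon3\int Q^6 .
\end{equation}
Let us explain its role informally. The width $\lambda$ of a core with mass $M+\kappa\mu/4$ is expected to obey $\lambda_t^2=1+\mu/\lambda^2-\ell^4/\lambda^4$, while its phase grows at the rate $\lambda^{-2}$; see~\cite{FP}. The total phase is then $\ell^{-1}F(\mu/\ell^2)$, where $F(s)=F(s,1)$ and
\begin{equation}\label{F}
F(s,e)=2\int_0^{\sqrt a}\frac{du}{\sqrt{e+su^2-u^4}}=2\int_0^{\pi/2}\frac{d\vartheta}{\sqrt{a\sin^2\vartheta+e/a}} .
\end{equation}
Here $e>0$, and $a$ is the positive root of $a^2=sa+e$. The second expression shows that $F$ is smooth and positive, and that
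\begin{equation}\label{Fprime}
F'(0)=\frac12\int_0^{\pi/2}\frac{\cos^2\vartheta\,d\vartheta}{(1+\sin^2\vartheta)^{3/2}}>0 .
\end{equation}

\section{Vanishing regularization as expanding dynamics}\label{sec_det}

The next theorem makes this picture rigorous.

\begin{theorem}[Passage through the blowup]\label{th_det}
There exist linearly independent bounded real-linear functionals $m_1,\dots,m_K:H^3\to\R$ with the following property. For every saturation $h$ there are $b,\eta>0$ such that, if $\ell$ is sufficiently small and $\|w\|_{H^3}\le b\ell^2$, then the regularized solution with $\psi(-T)=\psi_0+w$ exists on $[-T,T]$ and satisfies
\begin{equation}\label{approx}
\|\psi(t)-\widehat\Psi_{\theta^+}(t)\|_{H^1}\le\ell^{1/2}\quad\text{for}\quad \ell^\eta\le|t|\le T,
\end{equation}
where $\theta^+$ is given by (\ref{intro}).
\end{theorem}

The proof is postponed to Section~\ref{sec_proof}. For $w=0$, the theorem shows that the regularized solutions have no limit. Their limit points in $\mathcal X$ are exactly the continuations with $\theta=\theta^-+(\vartheta,\dots,\vartheta)$, $\vartheta\in\T$. Along a sequence of scales $\ell_N=2^{-N}\ell_0$, the phase shift $\vartheta^{(N)}=F(0)/\ell_N$ obeys
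\begin{equation}\label{doubling}
\vartheta^{(N+1)}=2\vartheta^{(N)}\pmod{2\pi}.
\end{equation}
Halving the regularization scale therefore acts on the continuations as the doubling map of the circle. This is the kind of chaotic RG dynamics for which spontaneous stochasticity was anticipated in~\cite{MR}.

\section{Spontaneously stochastic solutions}\label{sec_ss}

\begin{definition}
A random element $\xi$ of $H^3$ is a \textit{nondegenerate noise} if the vector $X=(m_1(\xi),\dots,m_K(\xi))$ has a probability density. We denote by $\mathcal P^{\varepsilon,\sigma}$ the law in $\mathcal X$ of the regularized solution with $\psi(-T)=\psi_0+\sigma\xi$. If this solution does not exist on $[-T,T]$, it is replaced by zero.
\end{definition}

Nondegeneracy can be checked without knowing the functionals $m_j$. It holds for every Gaussian field whose covariance is injective on the real Hilbert space $H^3$. It also holds for every convergent series $\sum\xi_ne_n$ with independent absolutely continuous real coefficients, if the real span of the $e_n$ is dense. Indeed, one can choose $K$ of the $e_n$ for which the matrix $m_j(e_n)$ is invertible, and condition on the other coefficients. No symmetry of the noise is required.

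\begin{theorem}[Spontaneous stochasticity]\label{th_ss}
Let $h$ be any saturation, $\xi$ any nondegenerate noise, and $\sigma=\sigma(\varepsilon)\ge0$.
\begin{itemize}
\item[(a)] If $\sigma/\varepsilon^{3/4}\to\infty$ and $\sigma/\varepsilon^{1/2}\to0$ as $\varepsilon\to0$, then $\mathcal P^{\varepsilon,\sigma}$ converges weakly to the law $\mathcal P^\infty$ of $\widehat\Psi_\theta$, where $\theta_1,\dots,\theta_K$ are independent and uniformly distributed on $\T$.
\item[(b)] If $\sigma/\ell^3\to\beta\in[0,\infty)$, and either $\beta=0$ or $\xi$ is Gaussian, then $\mathcal P^{\varepsilon,\sigma}$ has no limit as $\varepsilon\to0$.
\end{itemize}
\end{theorem}

\begin{proof}
In both cases $s=\sigma/\ell^2\to0$, so Theorem~\ref{th_det} applies to $w=\sigma\xi$ with probability tending to one. It therefore suffices to study the law on $\T^K$ of the phases $\theta_j^+=\theta_j^-+\ell^{-1}F(sX_j)$. We write them as
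\[
\theta_j^+=\theta_j^-+\frac{F(0)}\ell+\frac{\sigma F'(0)}{\ell^3}\,Y_j,\qquad Y_j=\frac{F(sX_j)-F(0)}{sF'(0)},
\]
with $Y=X$ if $s=0$. The map $X\mapsto Y$ tends to the identity in $C^1$ on compact sets. Since $X$ has a density, the law of $Y$ tends to that of $X$ in total variation.

In case (a), the coefficient of $Y$ tends to infinity by (\ref{Fprime}). The Riemann--Lebesgue lemma gives $\mathrm E\,e^{ik\cdot\theta^+}\to0$ for every nonzero $k\in\mathbb Z^K$, which proves the claim.

In case (b), take two sequences with $F(0)/\ell\equiv0$ and $F(0)/\ell\equiv\pi\pmod{2\pi}$. Along them, $\theta^+$ converges in law to $\theta^-+\beta F'(0)X$ and to its shift by $(\pi,\dots,\pi)$. The limiting values of $\mathrm E\,e^{i\theta_1^+}$ are nonzero and opposite. Since $\theta\mapsto\widehat\Psi_\theta$ is injective, the two limits in $\mathcal X$ differ.
\end{proof}

The measure $\mathcal P^\infty$ has no atoms and is supported on solutions of the deterministic problem (\ref{nls}), (\ref{ic}). It is universal, because its definition involves neither $h$, nor $\xi$, nor the function $\sigma(\varepsilon)$. For a single core without background, only an overall phase is random. In all other cases the randomness is visible in the intensity.

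\begin{corollary}
If $K\ge2$ or $z_*\ne0$, then under $\mathcal P^\infty$ the field $|\psi|^2$ on $(0,T]\times\R^2$ is not deterministic.
\end{corollary}

\begin{proof}
Otherwise, by continuity, $V=|\Psi_\theta|^2$ does not depend on $\theta$ for $t>0$. Each Fourier coefficient of $\Psi_\theta$ with respect to $\theta$ then solves $iu_t+\Delta u+Vu=0$ and has constant $L^2$ norm. Letting $t\to0$, we find that $\Psi_\theta=U_0+\sum_je^{i\theta_j}U_j$, where $\|U_0\|=\|z_*\|$ and $\|U_j\|^2=M$ for $j\ge1$. As $V$ does not depend on $\theta$, we have $U_1\overline U_j=0$ for all $j\ne1$. Hence $VU_1=|U_1|^2U_1$, and $U_1$ solves (\ref{nls}). The uniqueness in Proposition~\ref{prop_ideal}, applied to one core without background, gives $U_1=S(t,x-x_1)$. This function vanishes nowhere, so $U_j=0$ for all $j\ne1$. Thus $K=1$ and $z_*=0$.
\end{proof}

\section{Dynamics near the blowup}\label{sec_proof}

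This section proves Theorem~\ref{th_det}. We choose $\eta$ small, then $b$ small depending on $\eta$, and finally $\ell$ small. The time interval is split at $\pm t_1$, where $t_1=\ell^\eta$.

Constants in $O(\cdot)$, $\lesssim$ and $\asymp$ do not depend on $\eta$, $b$, $\ell$ or $w$. We write $\tO(Y)$ for a quantity bounded by $\ell^{-C\eta}Y$ with such a constant $C$; this notation absorbs powers of $t_1$ and of $\log\ell$. A prime on a function of time denotes its derivative.

We use the operator
\[
\Lop r=-\Delta r+r-2Q^2r-Q^2\bar r .
\]
Let $Q_1=Q+y\cdot\nabla Q$, and let $\varrho$ be the real radial Schwartz function with $\Lop\varrho=|y|^2Q$. The classical coercivity estimate~\cite{Wein,RS} states that, for $\omega=\varrho$ or $\omega=Q$ and all $r\in H^1$,
\begin{equation}\label{coer}
\langle\Lop r,r\rangle\ge c\|r\|_{H^1}^2-C\big(\langle r,Q\rangle^2+|\langle r,yQ\rangle|^2+\langle r,|y|^2Q\rangle^2+\langle r,i\omega\rangle^2\big).
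\end{equation}

\subsection{Before the blowup}

Let $w^{\rm lin}$ solve equation (\ref{nls}) linearized at $\Psi_{\theta^-}$, with $w^{\rm lin}(-T)=w$. By Lemma~\ref{lem_lin} in the Appendix, the linearized flow grows at most like a power of $1/|t|$, and $\langle w^{\rm lin},S_j\rangle'=O(|t|^\infty)\|w^{\rm lin}\|$. Hence
\begin{equation}\label{mj}
m_j(w)=\frac8\kappa\lim_{t\nearrow0}\langle w^{\rm lin}(t),S_j(t)\rangle
\end{equation}
defines a bounded functional, and the limit is attained with error $O(|t|^\infty)\|w\|_{H^3}$. Choosing $w$ so that $w^{\rm lin}(t')=S_k(t')$ gives $m_j(w)=(8M/\kappa)\delta_{jk}+O(|t'|^\infty)$. Taking $t'<0$ small, we see that the functionals are linearly independent.

As long as $t\le-t_1$ and $\|\psi-\Psi_{\theta^-}\|_{H^3}\le1$, the difference $\psi-\Psi_{\theta^-}$ solves the linearized equation with a source of size $\tO(\|\psi-\Psi_{\theta^-}\|_{H^3}^2+\varepsilon)$ in $H^3$. Duhamel's formula and continuity give, on $[-T,-t_1]$,
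\begin{equation}\label{before}
\|w^{\rm lin}\|_{H^3}=\tO(\ell^2),\qquad\|\psi-\Psi_{\theta^-}-w^{\rm lin}\|_{H^3}=\tO(\ell^4).
\end{equation}

\subsection{Parameters of the cores}

Now let $|t|\le t_1$. Define the reference width $L(t)$ by
\[
L''=2\ell^4/L^5,\qquad L'^2=1-\ell^4/L^4,\qquad L(t)+t\to0\ \text{ as }t\to-\infty .
\]
It decreases to its minimum $\ell$ at a time $t_c=O(\ell)$ and increases afterwards, and $L\asymp|t|+\ell$. At $t=-t_1$, both $L-t_1$ and $L'+1$ are $\tO(\ell^4)$. We put $L_*(t)=L(\min\{t,t_c\})$ and $R=L^{1/2}$.

Three families of weights are needed. First, $\chi_1,\dots,\chi_K\ge0$ is a fixed smooth partition of unity with compactly supported gradients and with $\chi_j=1$ near $x_j$. Second, $\zeta_0^2+\dots+\zeta_K^2=1$ is a partition with $|\nabla\zeta_j|\lesssim1/R$, in which $\zeta_j$ for $j\ge1$ equals one for $|x-x_j|\le R/2$ and vanishes for $|x-x_j|\ge R$. We denote by $\Omega$ the complement of the discs $|x-x_j|<R/2$.

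Third, take a smooth $\varphi$ with $\varphi(s)=s^2/2$ for $s\le1$, $0\le\varphi''\le1$, and $\varphi''=0$ for $s\ge2$. Let $\varphi_j$ be $R^2\varphi(|x-x_j|/R)$ multiplied by a fixed cutoff, which equals one near $x_j$ and has compact support inside $\{\chi_j=1\}$. Then $\varphi_j=|x-x_j|^2/2$ for $|x-x_j|\le R$, and
\begin{equation}\label{weights}
|\nabla\varphi_j|\lesssim R,\quad|\partial_t\nabla\varphi_j|\lesssim\frac RL,\quad|\Delta^2\varphi_j|\lesssim\frac1L,\quad-CR\le\nabla^2\varphi_j\le1+CR .
\end{equation}

Put $u=\psi-z$, $\rho=|u|^2$ and $J=2\im(\bar u\nabla u)$. The width $\lambda_j>0$, its velocity $p_j$, the excess mass $\mu_j$, the displacement $c_j$ and the momentum $P_j$ of a core are defined by
\begin{equation}\label{moments}
\begin{gathered}
\kappa\lambda_j^2=\int|\nabla\varphi_j|^2\rho,\qquad\kappa\lambda_jp_j=\int\nabla\varphi_j\cdot J,\qquad\frac{\kappa\mu_j}4=\int\chi_j\rho-M,\\
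Mc_j=\int\rho\nabla\varphi_j,\qquad P_j=\int\chi_jJ .
\end{gathered}
\end{equation}
With $\alpha_j=p_j/\lambda_j$ we set $v=u\exp(-\frac i2\sum_j\alpha_j\varphi_j)$ and $v_j=\zeta_jv$. For $j\ge1$ we write
\begin{equation}\label{decomp}
v_j=\frac{e^{i\gamma_j}}{\lambda_j}(Q+r_j)(y),\qquad y=\frac{x-x_j-c_j}{\lambda_j},
\end{equation}
where $\gamma_j$ is a continuous branch of $\arg\int v_jQ(y)\,dx$. Thus $\langle r_j,iQ\rangle=0$.

By (\ref{mj}) and (\ref{before}), at $t=-t_1$ we have
\begin{equation}\label{init}
\begin{gathered}
\lambda_j-t_1,\ \ p_j+1,\ \ c_j,\ \ P_j,\ \ \gamma_j-\theta_j^--1/t_1,\ \ \|r_j\|_{H^1},\ \ \|v_0\|_{H^1}=\tO(\ell^2),\\
\mu_j^0:=\mu_j(-t_1)=m_j(w)+\tO(\ell^4).
\end{gathered}
\end{equation}
Choose $\delta=\ell^{2-C_0\eta}$, with $C_0>0$ so large that the quantities in the first line are at most $\ell\delta^{1/2}\le\delta$. The remainder is measured by
\[
\N=\N_0+\|\nabla v_0\|^2+\frac1{L^2}\Big(\|v_0\|^2+\sum_j\|r_j\|_{H^1}^2\Big),\qquad\N_0=\frac{\delta^2}{L_*^2}.
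\]
We work on the maximal interval starting at $-t_1$ on which
\begin{equation}\label{boot}
\N\le\ell^{15/4}/L_*^2,\qquad|c_j|\le L,\qquad|\lambda_j/L-1|+|p_j-L'|\le\eta .
\end{equation}
In particular, $\N\le\ell^{7/4}$. These conditions bound the $H^1$ norm of $\psi$. We will improve each of them, which shows that the interval extends to $t_1$.

\subsection{Balance laws}

The profiles $Q$ in (\ref{decomp}) are $O(\ell^\infty)$ on $\Omega$. Apply the Gagliardo--Nirenberg inequality to $v=\sum_{j\ge0}\zeta_jv_j$ with these profiles removed. It shows that the norms $\|u\|_{L^q(\Omega)}$, $2\le q<\infty$, are bounded, and that
\begin{equation}\label{outer}
\|u\|_{L^2(\Omega)}^2\lesssim L^2\N,\qquad\|\nabla u\|_{L^2(\Omega)}^2\lesssim\N,\qquad\|u\|_{L^4(\Omega)}^4\lesssim L^2\N^2 .
\end{equation}
Outside $\Omega$, both $z$ and $z_t$ are $O(\ell^\infty)$. Note also that $\varepsilon\lesssim\delta^2\le L^2\N$. Therefore $u$ solves
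\[
iu_t+\Delta u+f(u)=g:=f(u)+|z|^2z-f(z+u),
\]
where $\|g\|_{L^2(\Omega)}\lesssim L\N^{1/2}$ and $\|g\|_{L^2(\R^2\setminus\Omega)}=O(\ell^\infty)$. With $\Pi=A-\rho\,dA/d\rho$ and any vector field $W$, we have
\begin{equation}\label{laws}
\begin{gathered}
\rho_t+\operatorname{div}J=2\im(\bar ug),\\
\int W\cdot J_t=\int\Big(4\re\sum_{k,l}\partial_kW_l\,\partial_ku\,\partial_l\bar u-\rho\,\Delta\operatorname{div}W+2\Pi\operatorname{div}W\Big)\\
{}+\langle g,\,4W\cdot\nabla u+2u\operatorname{div}W\rangle .
\end{gathered}
\end{equation}

We differentiate (\ref{moments}). Every term caused by the truncation of the weights is an integral over $\Omega$, and is estimated by (\ref{weights}) and (\ref{outer}). This gives
\begin{equation}\label{slow}
\begin{gathered}
\mu_j'=O(L\N),\qquad\sum_j\mu_j'=O(L^2\N),\qquad P_j'=O(\N),\\
Mc_j'=P_j+O(L\N),\qquad\lambda_j'=p_j+O(R\N).
\end{gathered}
\end{equation}
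For $p_j$ we use the identity
\[
4\nabla^2\varphi_j(\nabla u,\nabla\bar u)=4\nabla^2\varphi_j(\nabla v,\nabla\bar v)+2\alpha_j\nabla^2\varphi_j(\nabla\varphi_j,J)-\alpha_j^2\rho\,\nabla^2\varphi_j(\nabla\varphi_j,\nabla\varphi_j).
\]
The last two terms integrate to $\kappa p_j^2+O(R\N)$, which cancels $\kappa\lambda_j'p_j$ up to the same error. Hence
\begin{equation}\label{virial}
\kappa\lambda_jp_j'=4\int\nabla^2\varphi_j(\nabla v,\nabla\bar v)+2\int\Pi\,\Delta\varphi_j+O(R\N).
\end{equation}

By (\ref{boot}), we have $\int_{-t_1}^t\N\lesssim\ell^{15/4}L/L_*^2$ and $\int_{-t_1}^tL\N\lesssim\ell^{15/4}(|\log\ell|+L^2/L_*^2)$. Integrating (\ref{slow}), we get $|\mu_j|\lesssim\ell^2+\ell^{15/4}L^2/L_*^2$ and $|c_j|\lesssim\delta^{1/2}L$. The latter improves the second condition in (\ref{boot}). It also follows that
\begin{equation}\label{small}
|\mu_j|\lesssim L^2,\qquad|\mu_j|+|c_j|^2/L^2+\varepsilon/L^2\lesssim L\N_0^{1/2}.
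\end{equation}

Finally, consider the relative energy
\begin{align*}
\widetilde E&=E(\psi)-E_0(z)-2\langle iz_t,u\rangle\\
&=\|\nabla u\|^2-\int\Big(A(|z+u|^2)-\tfrac12|z|^4-2\re(|z|^2z\bar u)\Big).
\end{align*}
Conservation of $E(\psi)$ and $E_0(z)$, with the equations for $u$ and $z_t$, gives
\[
\widetilde E'=-2\big\langle z_t,\,f(z+u)-|z|^2z-2|z|^2u-z^2\bar u\big\rangle .
\]
In both $\widetilde E-E(u)$ and $\widetilde E'$, the complement of $\Omega$ contributes $O(\ell^\infty)$. On $\Omega$, the integrands are at least quadratic in $u$, apart from terms that integrate to $O(\varepsilon)$. Thus
\begin{equation}\label{energy}
\widetilde E=E(u)+O(L^2\N),\qquad\widetilde E'=O(L^2\N).
\end{equation}

\subsection{Control of the remainder}

Let $\Err$ denote any term of size $O(R\N+(\N_0\N)^{1/2})$. Define
\[
q_j=\frac1{\lambda_j^2}\Big(\langle\Lop r_j,r_j\rangle+\int\chi_j|v_0|^2\Big),\qquad\I_j=q_j+\int\nabla^2\varphi_j(\nabla v_0,\nabla\bar v_0).
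\]
We have $E_0(Q+r)+\|Q+r\|^2-M=\langle\Lop r,r\rangle+O(\|r\|_{H^1}^3)$ for small $r$, and
\begin{equation}\label{massj}
\|Q+r_j\|^2-M=\frac{\kappa\mu_j}4-\int\chi_j|v_0|^2 .
\end{equation}
Together with (\ref{ell}) and (\ref{small}), these relations yield
\begin{equation}\label{expand}
E_0(v_j)=q_j-\frac{\kappa\mu_j}{4\lambda_j^2}+\Err,\qquad\frac\varepsilon3\int|v_j|^6=\frac{\kappa\ell^4}{4\lambda_j^4}+\Err .
\end{equation}

We may replace $A$ by $\rho^2/2-\varepsilon\rho^3/3$ and $\Pi$ by $-\rho^2/2+2\varepsilon\rho^3/3$. Indeed, the errors are $O(\varepsilon^2\rho^4+\varepsilon^n\rho^{n+2})$ for some $n\ge2$, and they integrate to $O(\varepsilon^2/L^6)=O(\N_0)$. By (\ref{outer}) and the identity
\[
\sum_{j\ge0}|\nabla v_j|^2=|\nabla v|^2+|v|^2\sum_{j\ge0}|\nabla\zeta_j|^2,
\]
splitting $v$ into the pieces $v_j$ also costs only $\Err$, both in $E(v)$ and in (\ref{virial}). Therefore (\ref{virial}) becomes
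\begin{equation}\label{newton}
p_j'=-\frac{\mu_j}{\lambda_j^3}+\frac{2\ell^4}{\lambda_j^5}+\frac{4\I_j+\Err}{\kappa\lambda_j}.
\end{equation}
The definitions (\ref{moments}) give $E(u)=E(v)+\frac\kappa4\sum_jp_j^2$ exactly. Hence the functional
\[
\I=\widetilde E-\frac\kappa4\sum_j\Big(p_j^2-\frac{\mu_j}{\lambda_j^2}+\frac{\ell^4}{\lambda_j^4}\Big)
\]
satisfies, by (\ref{energy}) and (\ref{expand}),
\begin{equation}\label{Iexp}
\I=\sum_jq_j+\|\nabla v_0\|^2+\Err .
\end{equation}

Next we check that $\I$ controls $\N$. By (\ref{massj}), $\langle r_j,Q\rangle=O(|\mu_j|+L^2\N)$. Put $d_j=c_j/\lambda_j$. Since $r_j=-Q$ for $|y+d_j|\ge R/\lambda_j$, we have $\int|y+d_j|^k|r_j|^2\lesssim L\N$ for $k=1,2$. The definitions of $c_j$ and $\lambda_j$ then give
\[
\langle r_j,(y+d_j)Q\rangle=O(L\N),\qquad M|d_j|^2+2\langle r_j,|y+d_j|^2Q\rangle=O(L\N).
\]
By (\ref{small}), all scalar products in (\ref{coer}) with $\omega=Q$ are $O(L\N_0^{1/2}+L\N)$. Consequently,
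\begin{equation}\label{qlower}
q_j\ge\frac c{L^2}\Big(\|r_j\|_{H^1}^2+\int\chi_j|v_0|^2\Big)-C(\N_0+\N^2).
\end{equation}
By (\ref{Iexp}), we have $\I+C_1\N_0\asymp\N$ for a large constant $C_1$. For small $\ell$ we also have $R,\N\le\eta$, and so $\Err=O(\eta\N+\N_0/\eta)$. The supports of the $\varphi_j$ are disjoint. Hence (\ref{Iexp}), (\ref{qlower}) and the Hessian bounds in (\ref{weights}) imply
\begin{equation}\label{twosided}
-C(\eta\N+\N_0)\le\sum_j\I_j\le\I+C(\eta\N+\N_0/\eta).
\end{equation}

We differentiate $\I$ using (\ref{slow}), (\ref{small}), (\ref{energy}) and (\ref{newton}):
\[
\I'=-2\sum_j\alpha_j\I_j+\frac\kappa4\sum_j\frac{\mu_j'}{\lambda_j^2}+\frac{\Err}L .
\]
Here $\alpha_j=L'/L+O(\eta/L)$ and $\I_j=O(\N)$. The second sum equals $L^{-2}\sum_j\mu_j'+O(\eta\N/L)=O(\eta\N/L)$. Thus
\[
\I'=-\frac{2L'}L\sum_j\I_j+O\Big(\frac{\eta\N+\N_0/\eta}L\Big).
\]
We use the upper bound in (\ref{twosided}) while $L'<0$ and the lower bound while $L'>0$. Since $\N_0'/\N_0=2\max\{-L',0\}/L$, in both cases the ratio $Z=C_1+\I/\N_0\asymp\N/\N_0$ satisfies
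\[
Z'\le\frac CL\big(\eta Z+1/\eta\big).
\]
Initially $Z\lesssim1$, and $\int_{-t_1}^{t_1}dt/L\lesssim|\log\ell|$. Gronwall's inequality gives
\begin{equation}\label{Nfinal}
\N=\tO(\ell^4/L_*^2).
\end{equation}
For small $\eta$, this improves the first condition in (\ref{boot}).

\subsection{Widths and phases}

We drop the index $j$ from the parameters. By (\ref{slow}) and (\ref{Nfinal}), $\mu-\mu^0=\tO(\ell^4L^2/L_*^2)$. Hence (\ref{slow}) and (\ref{newton}) take the form
\begin{equation}\label{ode}
\lambda'=p+f_1,\qquad p'=-\frac{\mu^0}{\lambda^3}+\frac{2\ell^4}{\lambda^5}+f_2,
\end{equation}
with $|f_1|+L|f_2|=\tO(\ell^4/L_*^2)$ and $|\mu^0|\lesssim b\ell^2$.

Consider two solutions of (\ref{ode}) with different inputs $f_1,f_2$ and with $L/2\le\lambda\le2L$. Denote their differences by tildes, and put $Y=|\tilde\lambda-t\tilde p|/\ell+|\tilde p|$. Then $|\tilde\lambda|\lesssim LY$ and $|\tilde p'|\lesssim\ell^2Y/L^3+|\tilde f_2|$. It follows that $Y'\lesssim\ell Y/L^2+(|\tilde f_1|+L|\tilde f_2|)/\ell$. As $\int\ell L^{-2}dt\lesssim1$, we obtain
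\begin{equation}\label{compare}
\frac{|\tilde\lambda|}L+|\tilde p|\lesssim Y(-t_1)+\frac1\ell\int_{-t_1}^t\big(|\tilde f_1|+L|\tilde f_2|\big).
\end{equation}

The inputs of our solution contribute $\tO(\ell L)$ to the right-hand side. The pair $(L,L')$ solves (\ref{ode}) with $f_1=0$ and $f_2=\mu^0/L^3$, which contributes $O(b)$. The initial difference of these two solutions contributes $\tO(\ell)$. Thus $|\lambda/L-1|+|p-L'|\lesssim b$. For small $b$ this improves the last condition in (\ref{boot}), so all the estimates hold on $[-t_1,t_1]$.

Let $(\bar\lambda,\bar p)$ solve (\ref{ode}) with zero inputs and the same values at $-t_1$ as $(\lambda,p)$. By (\ref{compare}) and continuity, it also stays close to $(L,L')$, and
\begin{equation}\label{close}
|\lambda-\bar\lambda|/L+|p-\bar p|=\tO(\ell L).
\end{equation}
Its conserved energy is $e=\bar p^2-\mu^0/\bar\lambda^2+\ell^4/\bar\lambda^4=1+\tO(\ell^2)$, and $(\bar\lambda-t\bar p)'=O(\ell^2/L^2)$. Therefore
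\begin{equation}\label{exit}
\lambda(t_1),\ \bar\lambda(t_1)=t_1+\tO(\ell),\qquad p(t_1)=1+\tO(\ell).
\end{equation}
The function $\bar\lambda$ has exactly one turning point. On each side of it we use $\ell/\bar\lambda$ as the integration variable. With (\ref{F}), (\ref{close}) and (\ref{init}), this gives
\begin{equation}\label{total}
\int_{-t_1}^{t_1}\frac{dt}{\lambda^2}+\frac2{t_1}=\frac1\ell F\Big(\frac{\mu^0}{\ell^2},e\Big)+\tO(\ell)=\frac1\ell F\Big(\frac{m_j(w)}{\ell^2}\Big)+\tO(\ell).
\end{equation}

It remains to relate this integral to the phase. Let
\[
\Theta=\lambda^{-1}Q(y)\,e^{i\alpha|x-x_j|^2/4},\qquad G=\int u\overline\Theta=e^{i\gamma}\big(M+\langle r,Q\rangle\big)+O(\ell^\infty).
\]
The equation for $u$ gives $G'=\int u\,\overline{(\Theta_t-i\Delta\Theta)}+i\int f(u)\overline\Theta+O(\ell^\infty)$. By direct calculation, $\lambda e^{-i\alpha|x-x_j|^2/4}(\Theta_t-i\Delta\Theta)$ equals
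\[
-\frac i{\lambda^2}\Delta Q+\frac{p-\lambda'}\lambda\,Q_1+\frac{\alpha c-c'}\lambda\cdot\nabla Q+\frac i4\big(\lambda p'+p(p-\lambda')\big)\Big|y+\frac c\lambda\Big|^2Q .
\]
By the estimates above, the last three terms are $\tO(\ell/L)$ in $L^2$. So are the quantities $\|r\|_{H^1}/L^2$ and $\varepsilon/L^4$. Since $\int Q(\Delta Q+Q^3)=M$, we find $G'/G=i\lambda^{-2}+\tO(\ell/L)$. We integrate the imaginary part and use (\ref{init}) and (\ref{total}). The result is
\begin{equation}\label{phase}
\gamma_j(t_1)=\theta_j^+-1/t_1+\tO(\ell),
\end{equation}
with $\theta^+$ given by (\ref{intro}).

\subsection{After the blowup}

Put $D=\psi-\Psi_{\theta^+}$. Comparing (\ref{decomp}) with (\ref{S}) and using (\ref{Nfinal}), (\ref{exit}), (\ref{phase}) and the bound on $c_j$, we obtain $\|D(t_1)\|_{H^1}=\tO(\ell)$.

Let $B$ be the supremum of $\|D\|_{H^1}$ over an interval $[t_1,t]\subset[t_1,T]$, and suppose that $B\le1$. By (\ref{str}), the Strichartz norms of $D$ are $\tO(1)$. Interpolating them with $L^\infty_tH^1_x$, and using $W^{1,r}\subset L^\infty$ for $r>2$, we get $\|D\|_{L^q_tL^\infty_x}=\tO(B^{1/2})$ for each finite $q$. Hence $D$ solves the equation linearized at $\Psi_{\theta^+}$ with a source of size $\tO(B^{3/2}+\varepsilon)$ in $L^1_tH^1_x$.

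Lemma~\ref{lem_lin} gives $B=\tO(\ell+B^{3/2})$. For small $\eta$, continuity shows that the solution reaches $t=T$ with $B=\tO(\ell)\le\ell^{1/2}$. Together with (\ref{before}), this proves Theorem~\ref{th_det}. \qed

\section{Discussion}\label{sec_disc}

For the initial conditions (\ref{ic}), vanishing saturation alone does not select a continuation of the NLS equation past the blowup. Saturation together with a vanishing noise selects a probability law, and this law is the same for all saturations and all nondegenerate noises in the stated range of amplitudes. The mechanism agrees with the RG picture of~\cite{MR}, and it operates here in an unforced equation with continuous time and conserved mass and energy. The result has the following limitations.

\begin{itemize}
\item[] \textit{Initial conditions:} the family is infinite-dimensional, but it is not open. Pseudo-conformal blowup is unstable~\cite{MRS}, and our theorems say nothing about the stable log-log collapse. We also took the same collapse rate for all cores, which was used to estimate the exchange of mass between them.

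\item[] \textit{Noise:} the lower threshold $\varepsilon^{3/4}$ is sharp, whereas the condition $\sigma\ll\varepsilon^{1/2}$ comes from the proof. Does the same limit hold for stronger noise, or for a random force acting at all times?

\item[] \textit{Regularization:} universality is proved within the class (\ref{reg}) of conservative regularizations. Dissipative ones are expected to give different continuations~\cite{FK}. Do they have a universal law of their own?

\item[] \textit{Turbulence:} in our solutions, randomness is created once and has $K$ degrees of freedom. Its continual creation, which is expected in developed turbulence and when collapses proliferate~\cite{Ruff}, is beyond the present method.
\end{itemize}

\section{Appendix}

\subsection{Linearized equation}

The next lemma extends to several cores the polynomial bound of Weinstein~\cite{Wein}, which also underlies~\cite{BW}. Let $\Phi$ be a smooth function for $0<|t|\le T$, such that all space-time derivatives of $\Phi-\Phi_\theta$ are $O(|t|^\infty)$ in $L^2$, uniformly in $\theta$. We use it with $\Phi=\Phi_\theta$ and, once Proposition~\ref{prop_ideal} is proved, with $\Phi=\Psi_\theta$.

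\begin{lemma}\label{lem_lin}
Let $w$ solve
\begin{equation}\label{lin}
iw_t+\Delta w+2|\Phi|^2w+\Phi^2\bar w=0 .
\end{equation}
For every odd $k$ there is $C_k$, independent of $\theta$, such that
\[
\|w(t)\|_{H^k}\le C_k\min\{|t|,|t'|,1\}^{-C_k}\|w(t')\|_{H^k}
\]
whenever $t$ and $t'$ have the same sign. Moreover, $\langle w,S_j\rangle'=O(|t|^\infty)\|w\|$.
\end{lemma}

\begin{proof}
It suffices to consider smooth $w$ and small $\tau=|t|$. Put $n^2=\|\nabla w\|^2+\tau^{-2}\|w\|^2$. Let $W$ be a smooth compactly supported vector field, equal to $x-x_j$ near each $x_j$, with $\sup|W|$ small. Define
\[
\mathcal Q=n^2-\mathcal V-\frac1t\im\int\bar w\,W\cdot\nabla w,\qquad\mathcal V=\int2|\Phi|^2|w|^2+\re(\Phi^2\bar w^2).
\]
Denote by $d\mathcal V[\phi]$ the derivative of $\mathcal V$ with respect to $\Phi$ in the direction $\phi$. Equation (\ref{lin}) gives
\begin{gather*}
(\|\nabla w\|^2-\mathcal V)'=-d\mathcal V[\Phi_t],\qquad(\|w\|^2)'=d\mathcal V[i\Phi],\\
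\Big(\im\int\bar w\,W\cdot\nabla w\Big)'=d\mathcal V[W\cdot\nabla\Phi]+O(n^2).
\end{gather*}
By (\ref{S}), we have $|\Phi|\lesssim\tau^{-1}$ and $|\Phi_t+t^{-1}W\cdot\nabla\Phi-i\tau^{-2}\Phi|\lesssim\tau^{-2}$. Therefore $|\mathcal Q'|\lesssim n^2/\tau$.

For each $j$, write
\[
w=\tau^{-1}\exp\Big(i\theta_j+\frac{i|x-x_j|^2}{4t}-\frac it\Big)\,r_j\Big(t,\frac{x-x_j}\tau\Big).
\]
If $\Phi$ were equal to $S_j$, equation (\ref{lin}) would read $t^2\partial_tr_j=-i\Lop r_j$. Since $\Phi-S_j=O(\tau^\infty)$ for $|x-x_j|\le\tau^{1/2}$, every Schwartz function $\phi$ satisfies
\[
t^2\langle r_j,\phi\rangle'=\langle r_j,\Lop(i\phi)\rangle+O(\tau^\infty)\|w\| .
\]
Up to nonzero real factors, the map $\phi\mapsto\Lop(i\phi)$ acts as
\[
i\varrho\mapsto|y|^2Q\mapsto iQ_1\mapsto Q\mapsto0,\qquad y_lQ\mapsto i\partial_lQ\mapsto0\quad(l=1,2).
\]
The case $\phi=Q$ is the last claim of the lemma. Number the nonzero functions in each chain as $\phi_0,\phi_1,\dots$ from the left. Let $\mathbf b$ be the vector of all products $\tau^{-l}\langle r_j,\phi_l\rangle$, over all chains and all $j$. Then $|\mathbf b'|\lesssim|\mathbf b|/\tau+\|w\|$.

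We localize $\mathcal Q$ with a fixed quadratic partition of unity, whose first $K$ pieces are supported where $W=x-x_j$ and whose last piece vanishes near all $x_j$. The localization error is $O(\tau^2n^2)$. The last piece is coercive because $\Phi$ is bounded on its support and $\sup|W|$ is small. On the $j$th piece, completing the square gives $\tau^{-2}$ times the form $\langle\Lop\,\cdot,\cdot\rangle$ of the localized $r_j$, with an error $O((\tau^2+\sup|W|^2)n^2)$. By (\ref{coer}) with $\omega=\varrho$, the functional $\mathcal E=\mathcal Q+C\tau^{-2}|\mathbf b|^2$ with large $C$ satisfies
\[
n^2+\tau^{-2}|\mathbf b|^2\lesssim\mathcal E\lesssim\tau^{-6}n^2,\qquad|\mathcal E'|\lesssim\mathcal E/\tau .
\]
This proves the case $k=1$.

The function $\partial_t^lw$ solves (\ref{lin}) with a source that is linear in the lower time derivatives, with coefficients bounded by powers of $1/\tau$. Duhamel's formula and induction bound all these derivatives in $H^1$. By the equation, the norms $\|w\|_{H^{2m+1}}$ and $\sum_{l\le m}\|\partial_t^lw\|_{H^1}$ are equivalent up to powers of $\tau$. This proves the general case.
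\end{proof}

\subsection{Ideal solutions}

\begin{proof}[Proof of Proposition~\ref{prop_ideal}]
The products $zS_j$ and $S_iS_j$, $i\ne j$, are $O(|t|^\infty)$ with all their derivatives. Hence so is the residual $\mathcal R=i\partial_t\Phi_\theta+\Delta\Phi_\theta+|\Phi_\theta|^2\Phi_\theta$. Let $\mathcal U(t,t')$ be the propagator of (\ref{lin}) with $\Phi=\Phi_\theta$. The difference $w=\Psi_\theta-\Phi_\theta$ must solve
\[
w(t)=\int_0^t\mathcal U(t,t')\,i\big(\mathcal R+2\Phi_\theta|w|^2+\overline\Phi_\theta w^2+|w|^2w\big)(t')\,dt'.
\]
Let $k\ge3$ be odd. By Lemma~\ref{lem_lin}, the propagator and the coefficients lose only a fixed power of $|t'|$ in the algebra $H^k$. For large $n$, the right-hand side is therefore a contraction of the set $\{\|w(t)\|_{H^k}\le|t|^n\}$ on a short time interval, uniformly in $\theta$.

The solutions obtained for different $k$ and $n$ coincide, by uniqueness for $k=3$ and one fixed large $n$. This choice also fixes $T$, and persistence of regularity gives smoothness for all $0<|t|\le T$. Subtracting the equations for two values of $\theta$ and applying Gronwall's inequality gives continuity in $\theta$. Finally, the equation shows that the time derivatives of $w$ are also $O(|t|^\infty)$.
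\end{proof}

\end{document}
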